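# Optimal exponents in universal one-bit compressed sensing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct nonadaptive sign measurements that recover every unit vector with $\|x\|_1\le\sqrt k$ to Euclidean error $\tilde O(\sqrt{k/m})$ by linear programming. This is the rate of unquantized compressed sensing. The best previous rate was $\tilde O((k/m)^{1/3})$, which is optimal for Gaussian matrices. We determine the measurement complexity of this problem up to logarithmic factors in every dimension. We also recover all $k$-sparse binary vectors exactly from $O(k\log k\log n)$ signs, and prove the superset recovery conjecture of Matsumoto, Mazumdar and Pal. For both of these problems the previous bound was $\tilde O(k^{3/2})$.

## 1. Previous work and new results

A universal one-bit scheme is a fixed matrix $A\in\mathbb R^{m\times n}$ with a decoder that sees only $y=\operatorname{sign}(Ax)$ and succeeds for every $x$ in a given class. There is no adaptivity or dithering. As in [13], $\operatorname{sign}(0)=0$; using both $a$ and $-a$ for each row converts this to a two-valued sign. Throughout, $n\ge2$, the constants $c,C$ are absolute, and tildes hide logarithmic factors.

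### Approximately sparse vectors

Plan and Vershynin [15] initiated the study of one-bit recovery on
$$K_k=\{x\in\mathbb R^n:\ \|x\|_2=1,\ \|x\|_1\le\sqrt k\}.$$
They achieved error $\varepsilon$ with $\tilde O(k/\varepsilon^5)$ measurements. The best known bound is $\tilde O(k/\varepsilon^3)$ [14, 7, 6]. Chen, Mazumdar and Yuan [5] recently proved it optimal for Gaussian matrices and a broad class of sub-Gaussian ones. We show that the optimal exponent over all matrices is $2$.

**Theorem 1.** Let $4\le k\le n$ and $0<\varepsilon\le1/50$. Let $m^*$ be the least number of measurements that allows every $x\in K_k$ to be recovered to Euclidean error $\varepsilon$. Then
$$cM\le m^*\le CM\log n\,\log^5(k/\varepsilon),\qquad M=\min\Big\{\frac{k}{\varepsilon^2},\ \frac{\sqrt{kn}}{\varepsilon}\Big\}.$$
The upper bound is attained with probability at least $0.8$ by an efficiently samplable random matrix. The decoder is a linear program.

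For $k\le m\le n/2$, the optimal error is therefore $\tilde\Theta(\sqrt{k/m})$. This is the Kashin–Garnaev–Gluskin rate for recovering the $\ell_1$ ball of radius $\sqrt k$ from *exact* linear measurements (see [10]).

### Binary vectors

Acharya, Bhattacharyya and Kamath [1] asked how many signs determine every $k$-sparse binary vector. The best known bounds are $\Omega(k\log(n/k))$ and $\tilde O(k^{3/2})$ [12, 9]; see [8] for a recent account. For Gaussian matrices the exponent $3/2$ is necessary [3].

**Theorem 2.** For $1\le k\le n$, there is an integer matrix with $O(k\log(2k)\log n)$ rows from whose signs every $x\in\{0,1\}^n$ with $\|x\|_0\le k$ can be recovered exactly in polynomial time.

### Superset recovery

Here $x$ is an arbitrary $k$-sparse real vector. The decoder must output a set $\hat S\supseteq\operatorname{supp}x$ with $|\hat S|\le(1+\varepsilon)\|x\|_0$. Matsumoto, Mazumdar and Pal [13] achieved this with $O(\max\{k/\varepsilon,k^{3/2}\}\log(n/k))$ measurements whose nonzero entries are algebraically independent. They proved a lower bound $\tilde\Omega(k/\varepsilon)$ for large $n$, conjectured that linear dependence on $k$ is attainable, and asked about binary matrices.

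**Theorem 3.** For $1\le k\le n$ and $0<\varepsilon<1$, universal superset recovery is possible with a $0/1$ matrix having $O(\varepsilon^{-1}k\log(en/k))$ rows. Decoding takes time $O(\varepsilon^{-1}n\log(en/k))$.

For fixed $\varepsilon$ and $n\ge8k$, this is optimal up to a constant. Indeed, each output contains at most $4^k$ supports, so $3^m4^k\ge\binom nk$.

### The idea behind Theorem 1

Suppose $\|x\|_1=O(1)$ and we want one coordinate $x_i$ to accuracy $\varepsilon$. A standard linear sketch hashes the coordinates into $1/\varepsilon$ buckets, about $1/\varepsilon$ times. Reading a bucket sum to accuracy $\varepsilon$ takes $1/\varepsilon$ thresholds, for a total of $\varepsilon^{-3}$.

Instead, make the buckets the leaves of a binary tree. The sum at the leaf containing $i$ equals the sum at the root minus the sums at the siblings along its path. The sibling at depth $\ell$ does not contain $i$, so its sum is typically $O(2^{-\ell})$. It is therefore enough to give each node at depth $\ell$ about $2^{-\ell}/\varepsilon$ thresholds. Non-root nodes containing $i$ may overflow, but their values are not needed. Each level of each tree now costs $1/\varepsilon$, and the total is $\tilde O(\varepsilon^{-2})$.

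Hashing with random signs comes from CountSketch [4], and the use of one sketch per dyadic sparsity scale appears in [11].

## 2. Proof of Theorem 1

Write $L=\log(2n)$ and
$$\|z\|_{(k)}=\max\{\|z\|_2,\ \|z\|_1/\sqrt k\}.$$
Let $\sigma_r(x)$ be the $\ell_1$ norm of $x$ after its $r$ largest entries in magnitude are deleted. Call $x,x'$ *compatible* on a set of rows if $\langle a,x\rangle\langle a,x'\rangle\ge0$ for each such row $a$.

The upper bound will follow from this proposition, in which $k$ and $r$ may exceed $n$.

**Proposition 4.** Let $r\ge k\ge1$ be integers and let $0<\eta\le1$. There is a random matrix with $O(\eta^{-1}rL\log^5(2r))$ rows such that, with probability at least $0.8$, all compatible $x,x'\in K_k$ satisfy
$$\|x-x'\|_2\le C\,\frac{\eta\sqrt k+\sigma_r(x)+\sigma_r(x')}{\sqrt r}.$$

We use three standard facts [17].

- **Symmetrization and contraction.** Let $\gamma^1,\dots,\gamma^R$ be independent copies of a symmetric random vector $\gamma$, and let $\psi:\mathbb R\to\mathbb R$ be $b$-Lipschitz. Then
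$$\mathbb E\sup_{\|z\|_{(k)}\le1}\Big(\frac1R\sum_{\tau}\psi(\langle\gamma^\tau,z\rangle)-\mathbb E\psi(\langle\gamma,z\rangle)\Big)\le\frac{2b\sqrt k}{R}\,\mathbb E\Big\|\sum_\tau\gamma^\tau\Big\|_\infty. \tag{1}$$
- **Maxima.** The expected maximum absolute value of $n$ centered sub-Gaussian variables with variance proxy $v$ is at most $\sqrt{2vL}$.
- **McDiarmid's inequality.** Suppose a function of $R$ independent inputs changes by at most $1/R$ when one input changes. Then it exceeds its mean by $u$ with probability at most $e^{-2u^2R}$.

### 2.1 Simulating thresholds

Our measurements are homogeneous, so we cannot compare a linear form with a constant. We compare it with Gaussian reference forms, which are calibrated against each other.

**Lemma 5.** There are an absolute constant $B\ge1$ and a multiple $P=O(kL)$ of $50$ with the following property. With probability at least $0.9$, independent standard Gaussian vectors $g_1,\dots,g_P$ and a random graph $H$ on $[P]$ with $O(P)$ edges satisfy:

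- **(a)** For every $x\in K_k$, at least $0.98P$ indices $p$ have $1/B\le|\langle g_p,x\rangle|\le B$.
- **(b)** The average $P^{-1}\sum_p|\langle g_p,z\rangle|$ is at most $\|z\|_{(k)}$ for all $z$, and at least $1/2$ for $z\in K_k$.
- **(c)** Any two disjoint sets of $P/50$ vertices are joined by an edge of $H$.

*Proof.* Take a $B$-Lipschitz function $\psi:\mathbb R\to[0,1]$ that equals $1$ when $|u|\notin[1/B,B]$ and $0$ when $|u|\in[2/B,B/2]$. For a large constant $B$, its standard Gaussian mean is at most $0.01$.

Apply (1) to $\psi$, $|\cdot|$ and $-|\cdot|$. Each supremum is nonnegative, as $z=0$ shows, and has mean $O(B\sqrt{kL/P})$. If $P/(kL)$ is large enough, Markov's inequality makes all three at most $0.01$ with probability at least $0.95$. This gives (a). It also gives (b), since $\mathbb E|\langle g_p,z\rangle|=\sqrt{2/\pi}\,\|z\|_2$.

For (c), choose $CP$ pairs of vertices independently and uniformly. The failure probability is at most $4^P(1-1/2500)^{CP}\le0.05$ for large $C$. ∎

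Fix such $g_p$ and $H$. The *ruler* $\mathcal R(a,g;U,\Delta)$ consists of the rows $a-j\Delta g$ for all integers $j$ with $|j\Delta|\le U+\Delta$. It has at most $2U/\Delta+3$ rows.

Suppose $x,x'$ are compatible on this ruler and $\langle g,x\rangle\langle g,x'\rangle>0$. Then no grid point $j\Delta$ of the ruler lies strictly between
$$\alpha=\frac{\langle a,x\rangle}{\langle g,x\rangle}\quad\text{and}\quad\alpha'=\frac{\langle a,x'\rangle}{\langle g,x'\rangle}.$$
If $|\alpha|\le U$, there are grid points in both $[\alpha-\Delta,\alpha)$ and $(\alpha,\alpha+\Delta]$. Hence
$$|\alpha|\le U\quad\Longrightarrow\quad|\alpha-\alpha'|\le\Delta. \tag{2}$$

Given $Q\ge1$, put $\beta=1/(2B^4Q)$. The *calibration rows* are all the $g_p$ together with the rulers $\mathcal R(g_p,g_q;B^2,\beta)$ for the edges $pq$ of $H$. There are $O(PQ)$ of them.

For $0<\Delta\le U\le Q\Delta$, define the *meter*
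$$\mathcal M(a,p;U,\Delta)=\mathcal R\big(a,g_p;\,BU,\ \Delta/(2B^3)\big).$$
It has $O(U/\Delta)$ rows.

**Lemma 6.** Let $x,x'\in K_k$ be compatible on the calibration rows. Then there are $\lambda\in(0,B^2]$ and $G\subseteq[P]$ with $|G|\ge0.9P$ such that $h=x-\lambda x'$ has the following property. Whenever $p\in G$ and $x,x'$ are compatible on a meter $\mathcal M(a,p;U,\Delta)$,
$$|\langle a,x\rangle|\le U\quad\Longrightarrow\quad|\langle a,h\rangle|\le\Delta.$$

*Proof.* Put $u_p=\langle g_p,x\rangle$ and $u'_p=\langle g_p,x'\rangle$. Let $G_0$ be the set of indices where both have magnitude in $[1/B,B]$. By (a), $|G_0|\ge0.96P$. On $G_0$, compatibility gives $\lambda_p:=u_p/u'_p\in(0,B^2]$.

For an edge $pq$ inside $G_0$, (2) gives $|u_p/u_q-u'_p/u'_q|\le\beta$. Multiplying by $|u_q/u'_p|$ yields $|\lambda_p-\lambda_q|\le B^2\beta$.

Form $G$ by deleting from $G_0$ the $P/50$ indices with smallest $\lambda_p$ and the $P/50$ with largest $\lambda_p$. By (c), an edge joins the two deleted sets. So the remaining values lie in an interval of length $B^2\beta$. Let $\lambda$ be one of them. Then $|u_p-\lambda u'_p|\le B^3\beta$ for all $p\in G$.

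Now let $p\in G$ and $|\langle a,x\rangle|\le U$. Put $\alpha=\langle a,x\rangle/u_p$ and $\alpha'=\langle a,x'\rangle/u'_p$. Since $|\alpha|\le BU$, (2) gives $|\alpha-\alpha'|\le\Delta/(2B^3)$. Therefore
$$|\langle a,h\rangle|=\big|\alpha(u_p-\lambda u'_p)+\lambda u'_p(\alpha-\alpha')\big|\le B^4U\beta+\Delta/2\le\Delta.\qquad∎$$

### 2.2 Sparse random forms

Say that a random vector has *density at most $\theta$* if it has the form $\sum_{j\in T}\xi_je_j$, where the $\xi_j$ are independent uniform signs, $T$ is a random set independent of the signs, and $\Pr(j\in T)\le\theta$ for all $j$. The events $j\in T$ may be dependent. Put
$$\nu(\theta)=\min\{\theta\sqrt k,\ \sqrt\theta\}.$$

**Lemma 7.** If $\gamma^1,\dots,\gamma^R$ are independent copies of such a vector and $R\ge L\max\{k,1/\theta\}$, then
$$\mathbb E\sup_{\|z\|_{(k)}\le1}\frac1R\sum_\tau|\langle\gamma^\tau,z\rangle|\le6\nu(\theta).$$

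*Proof.* Let $D_j=\sum_\tau|\gamma_j^\tau|$, a binomial variable, and let $D=\max_jD_j$. Then
$$\mathbb ED\le\log\sum_j\mathbb Ee^{D_j}\le\log n+(e-1)R\theta\le3R\theta.$$
Since $\sum_\tau|\langle\gamma^\tau,z\rangle|\le D\|z\|_1$, the expectation in the lemma is at most $3\theta\sqrt k$.

Given the supports, each coordinate of $\sum_\tau\gamma^\tau$ is a sum of at most $D$ independent signs. Thus $\mathbb E\|\sum_\tau\gamma^\tau\|_\infty\le\sqrt{6LR\theta}$. Also $\mathbb E|\langle\gamma^1,z\rangle|\le\sqrt\theta\,\|z\|_2$. By (1), the expectation in the lemma is also at most
$$\sqrt\theta+2\sqrt{6kL\theta/R}\le6\sqrt\theta.\qquad∎$$

### 2.3 The matrix

Put $s=\lceil C_0r\log(2r)\rceil$ and $\Lambda=2+\log_2s$. Choose the absolute constant $C_0$ so large that $s\ge r$ and
$$200\sqrt{\Lambda/s}\le\frac1{4\sqrt r}. \tag{3}$$

For each $t\in\{1,2,4,\dots\}$ with $t\le\min\{s,n\}$, we build a forest. There are at most $\Lambda-1$ forests. The parameters of forest $t$ are
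$$\delta=\sqrt{\frac{k}{st}},\qquad w=\max\{k,\sqrt{st}\},\qquad J=\Big\lceil\log_2\frac sw\Big\rceil,\qquad\theta_\ell=\frac{2^{-\ell}}t.$$
Let $R$ be the least multiple of $P$ that is at least $200wL$. Since $\max\{k,t\}\le w\le s$, we have
$$1\le J+1\le\Lambda,\qquad s/w\le2^J\le2s/w,\qquad R2^J=O(sL).$$

In particular, $\theta_J\le w/(st)$. If $w=k$, this gives $\sqrt{\theta_J}\le\delta$. If $w=\sqrt{st}$, it gives $\theta_J\sqrt k\le\delta$. Moreover $1/\theta_J\le2st/w\le2w$. Consequently, for $0\le\ell\le J$,
$$\nu(\theta_\ell)\le2^{J-\ell}\delta\qquad\text{and}\qquad R\ge L\max\{k,1/\theta_\ell\}. \tag{4}$$

The forest consists of $R$ independent complete binary trees of depth $J$. In each tree, every coordinate $j$ is independently kept with probability $1/t$, placed at a uniform leaf, and given a uniform sign $\xi_j$. For a node $v$, let $a_v=\sum\xi_je_j$, summed over the kept coordinates in its subtree.

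Assign a reference index $p\in[P]$ to each tree, using every index equally often. For each node $v$ of depth $\ell$ in a tree with index $p$, include the meter $\mathcal M(a_v,p;U_\ell,\Delta)$, where
$$U_\ell=200\Lambda2^{J-\ell}\delta,\qquad\Delta=\eta\delta/\Lambda.$$
Finally, include the calibration rows for $Q=400\Lambda^2s/(k\eta)$. This value bounds every ratio $U_\ell/\Delta$.

One level of one tree uses $O(\Lambda^22^J/\eta)$ rows. One forest therefore uses $O(\Lambda^3sL/\eta)$ rows, and calibration uses $O(\Lambda^2sL/\eta)$. The total is
$$O(\Lambda^4sL/\eta)=O(\eta^{-1}rL\log^5(2r)).$$

### 2.4 Proof of Proposition 4

Fix $t$ and a set $S$ of $t$ coordinates. A tree of forest $t$ *isolates* $S$ if it keeps exactly one element $i\in S$. This has probability $(1-1/t)^{t-1}\ge1/e$.

In an isolating tree, let $v_0,\dots,v_J$ be the path from the root to the leaf of $i$. Define
$$\gamma_0=a_{v_0},\qquad\gamma_\ell=a_{\text{sibling of }v_\ell}\quad(1\le\ell\le J),\qquad\gamma_*=a_{v_J}-\xi_ie_i.$$
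Then
$$\xi_ie_i=\gamma_0-\gamma_1-\dots-\gamma_J-\gamma_*. \tag{5}$$
In a non-isolating tree, set all these vectors to zero.

The vector $\gamma_0$ has density at most $\theta_0$. The other vectors vanish on $S$, and the nodes defining them depend only on the placement of $S$. Conditioning on that placement shows that $\gamma_\ell$ has density at most $\theta_\ell$ and $\gamma_*$ has density at most $\theta_J$.

**Lemma 8.** With probability at least $0.9$, the following holds for every forest $t$, every $S$ of size $t$, and all $z,z'$ with $\|z\|_{(k)},\|z'\|_{(k)}\le1$. At least $R/5$ trees isolate $S$ and satisfy
$$|\langle\gamma_\ell,z\rangle|\le U_\ell\quad(0\le\ell\le J),\qquad|\langle\gamma_*,z'\rangle|\le200\delta.$$

*Proof.* Fix $t$ and $S$. For tree $\tau$, set
$$X_\tau(z,z')=\mathbf 1\{\tau\text{ does not isolate }S\}+\sum_{\ell=0}^J\frac{|\langle\gamma_\ell^\tau,z\rangle|}{U_\ell}+\frac{|\langle\gamma_*^\tau,z'\rangle|}{200\delta},$$
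and let
$$F_S=\sup_{z,z'}\frac1R\sum_\tau\min\{1,X_\tau(z,z')\}.$$
By Lemma 7 and (4),
$$\mathbb EF_S\le1-\frac1e+\frac{6(J+1)}{200\Lambda}+\frac6{200}<0.7.$$
Changing one tree changes $F_S$ by at most $1/R$. Hence
$$\Pr(F_S>0.8)\le e^{-R/50}\le(2n)^{-4t}.$$
The union bound over $t$ and $S$ is at most $\sum_{t\ge1}n^t(2n)^{-4t}<0.1$. When $F_S\le0.8$, each pair $z,z'$ has at least $R/5$ trees with $X_\tau<1$. These trees have the required properties. ∎

Assume the conclusions of Lemmas 5 and 8. Let $x,x'\in K_k$ be compatible, and take $G$ and $h=x-\lambda x'$ from Lemma 6. If $h=0$, then $x=x'$, so assume $h\ne0$. Let $h_1^*\ge h_2^*\ge\cdots$ be the magnitudes of the entries of $h$, and put $E=\eta+\|h\|_{(k)}$.

For each forest $t$, apply Lemma 8 with $S$ the set of the $t$ largest coordinates of $h$ in magnitude, $z=x$, and $z'=h/\|h\|_{(k)}$. At most $R/10$ trees have reference index outside $G$. So one of the trees supplied by the lemma has its index in $G$.

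In that tree, Lemma 6 gives $|\langle\gamma_\ell,h\rangle|\le\Delta$ for $0\le\ell\le J$. By (5),
$$h_t^*\le|h_i|\le(J+1)\Delta+200\delta\|h\|_{(k)}\le200E\sqrt{\frac k{st}}.$$

Group the ranks $j\le\min\{s,n\}$ into dyadic blocks $[t,2t)$. For $j>s$, use $h_j^*\le\|h\|_1/s$. This gives
$$\|h\|_2^2\le\sum_tt\,(h_t^*)^2+\frac{\|h\|_1^2}s\le200^2\Lambda\,\frac ks\,E^2.$$
By (3), $\|h\|_2\le\sqrt k\,E/(4\sqrt r)$.

Splitting off the $r$ largest coordinates of both $x$ and $x'$, and using $k\le r$, we get
$$\sqrt k\,\|h\|_{(k)}\le\sqrt{2r}\,\|h\|_2+\sigma_r(x)+\lambda\sigma_r(x').$$
Thus
$$\Big(1-\frac{\sqrt2}4\Big)\|h\|_2\le\frac{\eta\sqrt k+\sigma_r(x)+B^2\sigma_r(x')}{4\sqrt r}.$$
Finally, $|1-\lambda|\le\|h\|_2$ because $x,x'$ are unit vectors. So $\|x-x'\|_2\le2\|h\|_2$, which proves Proposition 4. ∎

### 2.5 The decoder and the upper bound

Use the matrix of Proposition 4 with $5k$ in place of $k$. Let $y_a$ be the sign observed on row $a$ for a signal $x\in K_k$. Following [15], find $z$ satisfying

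- $y_a\langle a,z\rangle\ge0$ for every row $a$, with $\langle a,z\rangle=0$ when $y_a=0$;
- $P^{-1}\sum_py_{g_p}\langle g_p,z\rangle=1$;
- $\|z\|_1\le2\sqrt k$.

This is a linear program. By Lemma 5(b), a positive multiple of $x$ is feasible, and every feasible $z$ has $\|z\|_{(5k)}\ge1$. Since $\|z\|_1/\sqrt{5k}<1$, it follows that $\|z\|_2\ge1$. The output $\hat x=z/\|z\|_2$ therefore lies in $K_{5k}$ and is compatible with $x$.

If $n\ge k/\varepsilon^2$, take $\eta=1$ and $r=\lceil C'k/\varepsilon^2\rceil$ for a large constant $C'$, and bound each tail $\sigma_r$ by $\sqrt{5k}$.

If $n<k/\varepsilon^2$, take $r=5n$ and $\eta=c'\varepsilon\sqrt{n/k}$ for a small constant $c'$. Both tails then vanish.

In either case, Proposition 4 gives $\|x-\hat x\|_2\le\varepsilon$. Also $r/\eta=O(M)$ and $\log(2r)=O(\log(k/\varepsilon))$. This proves the upper bound.

### 2.6 The lower bound

We apply the cell-counting argument of [12, 1] to a small ball lifted into $K_k$, as in [5]. Put
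$$d=\min\{n-1,\lfloor k/(50\varepsilon)^2\rfloor\},\qquad\rho=\tfrac12\min\{1,\sqrt{k/d}\}.$$
Then $d\ge k-1$ and $\rho\ge25\varepsilon$.

For $v\in\mathbb R^d$ with $\|v\|_2\le\rho$, let
$$x(v)=\frac{(1,v,0,\dots,0)}{\sqrt{1+\|v\|_2^2}}.$$
Since $\|x(v)\|_1\le1+\sqrt k/2\le\sqrt k$, this vector lies in $K_k$. Since $\rho\le1/2$, we also have $\|v-v'\|_2\le2\|x(v)-x(v')\|_2$.

Each measurement of $x(v)$ is the sign of an affine function of $v$. The resulting hyperplanes cut $\mathbb R^d$ into at most
$$\sum_{i\le d}\binom mi\le\big(e(m+d)/d\big)^d$$
open cells. If recovery to error $\varepsilon$ is possible, each cell meets the ball in a set of diameter at most $4\varepsilon$. Comparing volumes gives $\rho\le4e\varepsilon(m+d)/d$. As $\rho\ge8e\varepsilon$, we obtain
$$m\ge\frac{d\rho}{8e\varepsilon}=\Omega\Big(\frac{\sqrt{kd}}\varepsilon\Big)=\Omega(M).$$
This completes the proof of Theorem 1. ∎

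**Remark ($\ell_q$ balls).** Fix $0<q\le1$. A unit vector with $\|x\|_q\le k^{1/q-1/2}$ lies in $K_k$ by Hölder's inequality. It also satisfies $\sigma_r(x)\le r^{1-1/q}\|x\|_q$. Proposition 4 with $\eta=(k/r)^{1/q-1}$ therefore gives error $\tilde O((k/m)^{(2-q)/2})$ for any consistent estimate in this class. For every such $q$, this is polynomially smaller than the lower bound $\tilde\Omega((k/m)^{(2-q)/(2+q)})$ proved for sub-Gaussian designs in [5].

## 3. A hashing lemma

Theorems 2 and 3 use a form of the list union-free families of [13]. We include a proof.

Take $d$ partitions of $[n]$, each into $N$ labelled, possibly empty, *buckets*. Buckets of different partitions count as distinct, so every coordinate lies in exactly $d$ buckets.

For $j\in W\subseteq[n]$, a bucket $b$ is *private to $j$ in $W$* if $b\cap W=\{j\}$. Call $j$ *crowded in $W$* if more than $d/100$ of its buckets are not private.

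**Lemma 9.** Let $1\le t\le n$ and $0<\zeta<1$. There is such a family with $N=O(t)$ and $d=O(\zeta^{-1}\log(en/t))$ in which every nonempty $W$ with $|W|\le4t$ has fewer than $\zeta|W|$ crowded elements.

*Proof.* Put $N=\lceil800e^2t\rceil$ and $d=\lceil200\zeta^{-1}\log(30n/t)\rceil$. Make all placements independently and uniformly.

Fix $U\subseteq W$ with $|W|=w\le4t$ and $|U|=u\ge\zeta w$. Reveal the placements of $W\setminus U$ first, and then the $ud$ placements of $U$. Call one of the latter a *collision* if its bucket is already occupied. Each is a collision with conditional probability at most $w/N$.

In a bucket containing at least two elements of $W$, at least half of the placements from $U$ are collisions. So if all of $U$ is crowded, there are at least $a=\lceil ud/200\rceil$ collisions. The probability of this is at most
$$\binom{ud}a\Big(\frac wN\Big)^a\le\Big(\frac w{4et}\Big)^a\le\Big(\frac w{4et}\Big)^{w\log(30n/t)}\le\Big(\frac w{120n}\Big)^w.$$
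There are at most $(2en/w)^w$ pairs $(U,W)$ with $|W|=w$. Since $\sum_{w\ge1}(e/60)^w<1$, the required family exists. ∎

## 4. Proof of Theorem 3

Apply Lemma 9 with $t=k$ and $\zeta=\varepsilon/2$. The rows of $A$ are the indicator vectors of the $dN=O(\varepsilon^{-1}k\log(en/k))$ buckets.

**Decoder.** Start with $\hat S=\emptyset$ and mark every bucket whose measurement is nonzero. While some $j\notin\hat S$ has at least $d/2$ marked buckets, add $j$ to $\hat S$ and mark all its buckets.

This repeats the second pass of the decoder in [13] until nothing changes. It resembles the expander closure used in proof complexity [2]. With one counter per coordinate, it takes time $O(nd)$.

Let $S=\operatorname{supp}x$. If $S$ is empty, so is the output. Assume $S\ne\emptyset$.

*There are no false negatives.* Suppose $W=S\setminus\hat S$ is nonempty at termination. Some $j\in W$ is not crowded in $W$, so at least $0.99d$ of its buckets are private in $W$. More than $d/2$ of its buckets are unmarked. Hence it has a bucket $b$ that is both private and unmarked.

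An unmarked bucket contains no element of $\hat S$. Thus $b\cap S=\{j\}$, and the measurement of $b$ is $\operatorname{sign}(x_j)\ne0$. But then $b$ was marked at the start, a contradiction.

*There are at most $\varepsilon|S|$ false positives.* Otherwise, let $F$ consist of the first $\lfloor\varepsilon|S|\rfloor+1$ false positives, and put $W=S\cup F$. Then $|W|\le2|S|$.

Just before an element $j\in F$ was added, every marked bucket contained an element of $S$ or an earlier element of $F$. So every $j\in F$ is crowded in $W$. This contradicts Lemma 9, because $|F|>\varepsilon|S|\ge\zeta|W|$. ∎

## 5. Proof of Theorem 2

For each $t\in\{1,2,4,\dots\}$ with $t\le k$, take a family $\mathcal H_t$ from Lemma 9 with $\zeta=1/100$. For each bucket $b$ of $\mathcal H_t$, include the rows
$$2k\,\mathbf 1_b-i\,\mathbf 1_{[n]},\qquad i=0,1,\dots,\lceil200k/t\rceil.$$
Scale $t$ has $O(t\log(en/t))$ buckets with $O(k/t)$ rows each. The total is $O(k\log(2k)\log n)$.

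The rows with $i=0$ identify the zero vector. For $x=\mathbf 1_S\ne0$, the rows of $b$ compare
$$f_b(S)=\frac{|b\cap S|}{|S|}$$
with the thresholds $i/(2k)$.

### 5.1 Distinct sets have distinct signs

Lemma 9 has the following consequence for $\mathcal H_t$. If $|W|\le4t$, then
$$\#\{(j,b):j\in b\cap W,\ |b\cap W|\ge2\}\le d|W|/50. \tag{6}$$
Indeed, the crowded elements and the remaining elements each contribute at most $d|W|/100$.

Let $S\ne S'$ be nonempty sets of sizes $w,w'$ with $k\ge w\ge w'$. Put $U=S\setminus S'$ and $u=|U|\ge1$. Then $|S'\setminus S|\le u$ and $w-w'\le u$. Use the scale with $t\le u<2t$.

Let $\mathcal N$ be the set of buckets meeting $U$. By (6), $|\mathcal N|\ge0.98du$. For any $T$ disjoint from $U$ with $|T|\le u$, applying (6) to $U\cup T$ gives
$$\sum_{b\in\mathcal N}|b\cap T|\le0.04du. \tag{7}$$

Taking $T=S'\setminus S$ shows that at least $0.94du$ buckets of $\mathcal N$ avoid $S'\setminus S$. Next, split $S'$ into at most $2w/u$ sets of size at most $u$. Summing (7) gives $\sum_{b\in\mathcal N}|b\cap S'|\le0.08dw$. Hence some bucket $b$ satisfies
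$$a:=|b\cap S'|\le\frac w{10u},\qquad|b\cap S|\ge a+1.$$

If $a\ge1$, then $u\le w/10$, so $w'\ge0.9w$ and $a/w'\le1/(9u)$. The last inequality also holds when $a=0$. Therefore
$$f_b(S')\le\frac1{9t},\qquad f_b(S)-f_b(S')\ge\frac1w\Big(1-\frac a{w'}(w-w')\Big)\ge\frac8{9k}.$$
One of our thresholds lies in $[f_b(S'),f_b(S))$. Its row is positive on $\mathbf 1_S$ and nonpositive on $\mathbf 1_{S'}$.

### 5.2 Decoding

First suppose $w=|S|$ is known. Call a bucket of $\mathcal H_t$ *light* if $|b\cap S|\le100w/t$, and *heavy* otherwise. There are at most $dt/100$ heavy buckets. The possible values of $f_b(S)$ are at least $1/k$ apart. So the measurements identify the light buckets and give their exact counts.

We use bit flipping, as for expander codes [16], with one round per scale in decreasing order. Start with $\hat S=\emptyset$. We maintain that the error set $D=S\triangle\hat S$ has size less than $2t$ on entering scale $t$. This holds at the largest scale.

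Call a bucket *wrong* if it is light and $|b\cap S|\ne|b\cap\hat S|$. Simultaneously flip the membership in $\hat S$ of every coordinate with at least $d/2$ wrong buckets. Two kinds of error can remain.

- **Elements of $D$ that are not flipped.** A light bucket that is private in $D$ is wrong. So each such element is either crowded in $D$ or has at least $0.49d$ heavy private buckets. There are at most $t/50+t/49$ of these elements.
- **Flipped elements outside $D$.** Each has at least $d/2$ buckets meeting $D$. If there were $\lceil t/2\rceil$ of them, they would all be crowded in their union with $D$, a set of size at most $3t$. Lemma 9 excludes this, so there are fewer than $t/2$.

Fewer than $t$ errors remain, which maintains the invariant. After scale $t=1$, we have $\hat S=S$.

When $w$ is unknown, run this procedure for each $w=1,\dots,k$. Output a candidate of size at most $k$ that reproduces the observed signs. The correct $w$ yields $S$, and by Section 5.1 no other set passes the test. ∎

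## 6. Scope

The three theorems determine the polynomial order of the measurement complexity for these problems in the noiseless model. Except for Theorem 3 with fixed $\varepsilon$, we do not claim that the logarithmic factors are optimal. We also do not claim that the exponent for $\ell_q$ balls is optimal when $q<1$.
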